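\documentclass[oneside,reqno,11pt]{amsart}
\usepackage[top=1in,bottom=1.25in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
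\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spe}{sp}

\begin{document}
\title[Mirror Curves and Stability Conditions for Dimer Models]{Mirror Curves and Stability Conditions for Dimer Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every toric Calabi--Yau threefold which is a projective crepant resolution with a compact divisor, we show that the periods of any nondegenerate mirror curve form the central charge of a Bridgeland stability condition on the category of the associated dimer model. These stability conditions vary holomorphically over the universal cover of the entire moduli space of mirror curves. Their monodromy is realized by autoequivalences, and each projective crepant resolution appears at its large volume limit. The proof starts from the conifold and applies a maximum principle for the support property along families of annuli.
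\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A consistent dimer model on a torus is a quiver with potential whose Jacobi algebra $J$ is a noncommutative crepant resolution of a toric Gorenstein threefold $X_P$. Here $X_P$ is defined by the cone over a convex lattice polygon $P$, and every polygon occurs \cite{Bro12}. The projective crepant resolutions $Y\to X_P$ correspond to the regular unimodular triangulations of $P$. The dimer model sees all of them at once.

\begin{thm}[\cite{IU16}]\label{thm:IU}
Every such $Y$ has a tilting bundle with endomorphism algebra $J$. The resulting equivalence identifies complexes with nilpotent cohomology modules with the category $\cD_0(Y)\subset D^b(Y)$ of complexes supported over the torus fixed point of $X_P$. In particular, $K_0(\cD_0(Y))$ and $K_0(Y)$ are dual lattices.
\end{thm}

The mirror of this geometry is the curve
\[
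\Sigma_f=\{f=0\}\subset\TT=(\C^\times)^2,\qquad f=\sum_{v\in P\cap\Z^2}c_vx^v,
\]
where $f$ belongs to the space $\cM_P$ of nondegenerate Laurent polynomials with Newton polygon $P$. Cho, Hong, Jin and Lee \cite{CHJL25} identify the symplectic cohomology of $\Sigma_f$ with the Hochschild cohomology of the Landau--Ginzburg model defined on $J$. That is the half of closed-string mirror symmetry in which the curve is the $A$-model, and it is the same for all $f$.

This paper concerns the other half, in which the complex structure of the curve should match the K\"ahler structure of the threefold. Consider the lattice and the period map
\[
\Gamma_f=H_2(\TT,\Sigma_f;\Z),\qquad
\Pi_f(\gamma)=\frac1{(2\pi i)^2}\int_\gamma\frac{dx_1}{x_1}\wedge\frac{dx_2}{x_2}.
\]
Douglas' $\Pi$-stability \cite{Dou02}, as formulated by Bridgeland \cite{Bri07,Bri09}, predicts that $\Pi_f$ is the central charge of a stability condition on $\cD_0(Y)$ for \emph{every} $f\in\cM_P$. This is what gives a meaning to the BPS spectrum of a given mirror curve. The difficulty is that periods of integral cycles do vanish at smooth curves. One has to show that such cycles never carry stable objects there, without being able to list the stable objects.

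When there is no compact divisor, stability conditions are governed by root systems; see for example \cite{Tod08}. With a compact divisor, the prediction was proved for local $\mathbb P^2$ by Bayer and Macr\`i \cite{BM11}, using the classification of stable sheaves on $\mathbb P^2$ (see also \cite{BDLP22}). For local $\mathbb P^1\times\mathbb P^1$, detailed evidence is given in \cite{LPR24}, and loci fixed by a finite symmetry are treated in \cite{BDG24}. We know of no published proof over the whole moduli space for any other polygon with an interior point. The recent existence theorems for projective varieties \cite{Li26,OAI26} concern the large volume region and the Gepner point of the quintic.

Our main result proves the prediction for all polygons.

\begin{thm}\label{thm:main}
Let $P$ be a convex lattice polygon with an interior lattice point, and let $Y\to X_P$ be a projective crepant resolution. Over the universal cover $\widetilde\cM_P$ there are a holomorphic map and a flat isomorphism
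\[
\sigma:\widetilde\cM_P\longrightarrow\Stab(\cD_0(Y)),\qquad \iota:K_0(\cD_0(Y))\xrightarrow{\ \cong\ }\Gamma_f,
\]
with the following properties.
\begin{enumerate}
\item[(i)] The central charge of $\sigma_f$ is $\Pi_f\circ\iota$, and $\sigma_f$ has the support property on the full Grothendieck group.
\item[(ii)] Every deck transformation acts on the pair $(\sigma,\iota)$ as an autoequivalence of $\cD_0(Y)$.
\item[(iii)] Write $c_v=e^{2\pi it(v)}$. The region where $\Im t$ is sufficiently convex for the triangulation of $Y$ has a lift to $\widetilde\cM_P$ on which all skyscraper sheaves in $\cD_0(Y)$ are stable of phase $0$. On this lift, for every toric divisor $D$,
\[
\sigma_{t+D}=\sigma_t\otimes\cO(D),\qquad\text{and}\qquad
\chi(\cO(D),E)=\iota(E)\cdot\R_{>0}^2\quad\text{when }\Re t=D.
\]
\item[(iv)] For any other projective crepant resolution $Y'$, some equivalence $\cD_0(Y)\cong\cD_0(Y')$ identifies the two families.
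\end{enumerate}
\end{thm}

Thus a single family on the dimer category passes through all the geometric phases. The last formula in (iii) determines $\iota$. It is the usual normalization of mirror symmetry, in which $\cO$ corresponds to the positive real locus and line bundles correspond to monodromy (compare \cite{Iri09}). The proof has two parts.

\medskip
\noindent\textbf{The parallelogram case.}
Let $\Delta$ be a parallelogram with primitive edges. If only its four vertices occur in $f$, then $\Sigma_f$ is a cover of the mirror curve of the conifold, and the stability conditions are classical. Up to rescaling, these $f$ form an annulus which can be deformed to pass through any point of $\cM_\Delta$ while hardly changing near its two ends. The logarithm of the best constant in the support property is subharmonic. So control at the two ends gives control everywhere, and the stability conditions survive the deformation (Theorem \ref{thm:par}).

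\medskip
\noindent\textbf{The general case.}
We place $P$ inside a large $\Delta$ and let the coefficients outside $P$ tend to zero. The objects whose mass stays bounded inherit a limiting stability condition, and we must identify them. The main tool is an a priori estimate (Proposition \ref{prop:apriori}): if the central charges of a holomorphic family satisfy differential equations with bounded coefficients, then the logarithmic derivative of the charge of any semistable object is bounded. It allows us to follow the skyscraper sheaves from one triangulation of $\Delta$ to the next, until we reach one that contains the triangulation of $P$.

\begin{remark}
Several ideas are borrowed. The support property, and the fact that convex inequalities on classes persist under wall-crossing, are due to Kontsevich and Soibelman \cite{KS08}; see also \cite{Bay19}. Our use of annuli follows Hartogs' continuity principle, and the rescaling in Proposition \ref{prop:apriori} is that of Zalcman \cite{Zal75}. Enlarging $P$ to a simpler polygon is the standard way to construct dimer models; see \cite{SVdB20}. Limits of stability conditions under a hierarchy of masses are studied in \cite{HLJR}, and the comparison of $\sigma$ with $\sigma\otimes L$ is central in \cite{Li26}.
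\end{remark}

The map $\sigma$ is an immersion modulo rescalings of $f$ and $x$ (Remark \ref{rmk:imm}). We do not address whether the induced map to the quotient of $\Stab$ by autoequivalences is injective.

\begin{center}{\bf Notations}\end{center}
\begin{itemize}
\item $\vol(Q)$ : twice the Euclidean area of a polygon $Q$
\item $\cS$, $\cT$ : a regular lattice subdivision and a regular lattice triangulation
\item $X_\cS$, $\cY_\cT$ : the associated toric variety and smooth toric stack
\item $\one_v$ : the indicator function of a lattice point $v$, and its toric divisor
\item $m_\sigma$, $\phi^\pm_\sigma$ : the mass and the extreme Harder--Narasimhan (HN) phases
\item $C$, $c$ : positive constants, which may change from line to line
\end{itemize}

\section{Stability preliminaries: holomorphic families and a priori estimates}

\subsection{Stability conditions}
Let $\cD$ be a triangulated category with a homomorphism from $K_0(\cD)$ to a lattice $K$ of finite rank. All stability conditions $\sigma=(Z,\cP)$ have the \emph{support property}: $\|E\|\le C|Z(E)|$ for semistable $E$, where $\|\cdot\|$ is a norm on $K_\R$. The space $\Stab(\cD)$ has the generalized metric
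\[
d(\sigma,\sigma')=\sup_{E\ne0}\max\Big\{|\phi^\pm_\sigma(E)-\phi^\pm_{\sigma'}(E)|,\ \Big|\log\frac{m_\sigma(E)}{m_{\sigma'}(E)}\Big|\Big\}.
\]
We use the following standard facts \cite{Bri07,Bay19,BM11,Ike21}.

\begin{itemize}
\item[(S1)] The map $\sigma\mapsto Z$ is a local homeomorphism. There is a universal $\eta_0>0$ with the following property. If $\eta\le\eta_0$ and $|Z'(E)-Z(E)|\le\eta|Z(E)|$ for all $\sigma$-semistable $E$, then the segment from $Z$ to $Z'$ lifts to a path starting at $\sigma$ and staying within distance $2\eta$ of it. In particular, a smooth path along which $|\dot Z(E)|\le C|Z(E)|$ for semistable $E$ is $2C$-Lipschitz.
\item[(S2)] For a fixed object, stability is an open condition and semistability is a closed condition. Every object has a finite filtration by stable objects whose masses add up to its mass.
\item[(S3)] Mass is subadditive on exact triangles.
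\end{itemize}
By the support property, objects of bounded mass have finitely many classes, and the masses of nonzero objects are bounded below, locally uniformly in $\sigma$.

\subsection{The maximum principle}

\begin{lemma}\label{lem:psh}
Let $\sigma_b$ be a holomorphic family of stability conditions and $p_b$ a continuous family of seminorms on $K_\R$. For $\eps\ge0$ put
\[
\kappa_\eps(b)=\sup\big\{p_b(E)/|Z_b(E)|^{1+\eps}: E\text{ is }\sigma_b\text{-semistable}\big\}.
\]
\begin{enumerate}
\item[(i)] $\kappa_\eps$ is continuous. For $\eps>0$ the supremum is attained by a stable object.
\item[(ii)] If the $p_b$ are norms and $\log p_b(\gamma)$ is plurisubharmonic for each $\gamma\neq0$, then $\log\kappa_0$ is plurisubharmonic.
\item[(iii)] For each $E\ne0$, the function $\log m_b(E)$ is plurisubharmonic.
\end{enumerate}
\end{lemma}

\begin{proof}
If $E$ has stable factors $E_i$, then $p(E)\le\sum p(E_i)$ and $m(E)^{1+\eps}\ge\sum m(E_i)^{1+\eps}$. So $\kappa_\eps$ is the supremum of $p/m^{1+\eps}$ over stable objects, and also over all nonzero objects. The second description gives continuity, since all masses change by a factor at most $e^{d}$ and $\|E\|\le Cm(E)$. For $\eps>0$ the ratio tends to zero as the mass grows, so only finitely many classes compete. This proves (i).

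Let $\eps>0$, and let the stable object $E$ attain $\kappa_\eps(b_0)$. It remains stable near $b_0$. There $\log\kappa_\eps$ dominates the plurisubharmonic function $\log p_b(E)-(1+\eps)\log|Z_b(E)|$, with equality at $b_0$. Hence $\log\kappa_\eps$ satisfies the local sub-mean value inequality. If $\mu>0$ is a local lower bound for masses, then $\mu^\eps\kappa_\eps$ increases to the continuous function $\kappa_0$ as $\eps\downarrow0$. This proves (ii).

For (iii), let $E_i$ be the HN factors at $b_0$. Near $b_0$ their ranges of phases are disjoint. So $m_b(E)=\sum m_b(E_i)\ge\sum|Z_b(E_i)|$ with equality at $b_0$, and we conclude in the same way.
\end{proof}

\subsection{An a priori estimate}
For a holomorphic function $F$, write $\|F\|_r=(\sum_{|\alpha|\le r}|\partial^\alpha F|^2)^{1/2}$ for the norm of its $r$-jet at a given point.

\begin{prop}\label{prop:apriori}
Let $\sigma_b$ be a holomorphic family over the unit ball of $\C^e$, and let $r\geq1$. Suppose that at each $b$, every $\sigma_b$-semistable $E$ satisfies $\|Z(E)\|_{r+1}\le A\|Z(E)\|_r$. Then at $b=0$ every semistable $E$ satisfies $\|Z(E)\|_r\le C|Z(E)|$, where $C$ depends only on $e$, $r$ and $A$.
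\end{prop}

\begin{proof}
By Lemma \ref{lem:psh}, the function
\[
H(b)=\max_{1\le|\alpha|\le r}\ \sup_{E\ \text{semistable}}|\partial^\alpha Z(E)/Z(E)|^{1/|\alpha|}
\]
is continuous. We must bound $R=H(0)/4$, and may assume $R\ge1$. Let $b_0$ maximize $(\frac12-|b|)H(b)$, and put $H_0=H(b_0)$. Then $H_0\ge4R$, and $H\le2H_0$ on the ball of radius $R/H_0$ about $b_0$.

Use the coordinate $\zeta=H_0(b-b_0)$ on this ball, and let $X=X(E)$ be the vector of derivatives $\partial_\zeta^\alpha Z(E)$, $|\alpha|\le r$. For $|\zeta|\le R$ and semistable $E$ we have
\[
|X|\le C_1|Z|,\qquad \partial_jX=N_jX+O(A/R)|X|.
\]
Here $C_1\ge2$ depends only on $e$ and $r$, and the $N_j$ are the nilpotent shift operators on jets. At $\zeta=0$ the supremum of $|X|/|Z|$ is at least $\sqrt2$.

Maximize
\[
\log|X|-(1+\eps)\log|Z|-2(\log C_1)|\zeta|^2/R^2
\]
over $|\zeta|\le R$ and semistable $E$. For small $\eps>0$ the maximum exceeds $\log1.3$, while $-\eps\log|Z|\le\log1.1$ throughout. By Lemma \ref{lem:psh} the maximum is attained by a stable object $E$. At the maximum we have $|\zeta|<R$ and $|X|\ge1.1|Z|$. Since $E$ remains stable nearby and $\log|Z(E)|$ is pluriharmonic,
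\[
\sum_j\frac{|X\wedge\partial_jX|^2}{|X|^4}=\sum_j\partial_j\bar\partial_j\log|X|^2\le\frac{4e\log C_1}{R^2}.
\]
The common eigenvectors of the $N_j$ are the jets of constants, for which $|X|=|Z|$. By compactness, $\sum_j|X\wedge N_jX|^2/|X|^4$ has a positive lower bound on the set $|X|\ge1.1|Z|$. This bounds $R$.
\end{proof}

\section{Mirror curves and toric Calabi--Yau threefolds}

Throughout this section, $\Delta$ is any convex lattice polygon and $A=\Delta\cap\Z^2$.

\subsection{Periods}\label{subsec:periods}
A polynomial $f=\sum_{v\in A}c_vx^v$ is \emph{nondegenerate} if, for each face of $\Delta$ (including $\Delta$ and its vertices), the part of $f$ on that face has no singular zero in $\TT$. Over the space $\cM_\Delta$ of such $f$, the groups $\Gamma_f$ form a local system of lattices of rank $\vol(\Delta)$. The group $(\C^\times)^3$ acts by rescaling $f$ and $x$, and preserves periods. With $\hat v=(v,1)$ and $\partial=\partial/\partial c$, the periods satisfy the GKZ equations
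\begin{equation}\label{eqn:gkz}
\sum_v\hat v\,c_v\partial_v\Pi=0,\qquad \partial^\alpha\Pi=\partial^\beta\Pi\quad\text{if }\sum\alpha_v\hat v=\sum\beta_v\hat v .
\end{equation}
A class in $\Gamma_f\otimes\C$ is determined by the germ of its period. For these facts, see \cite{Bat93,KM10}.

Let $\delta\in\Gamma_f$ be the class of the compact torus, so $\Pi(\delta)=1$. If $f$ has no zero on $\R^2_{>0}$, intersection with this plane defines $\rho:\Gamma_f\to\Z$, with the sign fixed by $\rho(\delta)=1$.

For a set $V\subset A$ containing the vertices and for $t\in\C^V$, put $f_t=\sum_{v\in V}e^{2\pi it(v)}x^v$. Over a convex set of $t$ on which $f_t$ is nondegenerate, $\Gamma$ is constant. For $D\in\Z^V$ we write $\rho_D$ for the functional $\rho$ computed on the part of this set where $|\Re t(v)-D(v)|<\frac14$ for all $v$, if that part is nonempty. Adding a real affine function to $t$ translates the curve in $\TT$. So $\rho_D$ depends only on $D$ modulo integral affine functions.

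\subsection{Tropical limits}\label{subsec:trop}
Let $\cS$ be a regular subdivision of $\Delta$, and $PL(\cS)$ the space of continuous complex functions that are affine on each cell. The \emph{depth} of $t\in PL(\cS)$ is the smallest jump of the normal derivative of $\Im t$ across an interior edge. It is positive exactly when $\Im t$ is strictly convex for $\cS$. We say that $t$ is \emph{deep} when its depth is sufficiently large. Let $\cM_\cS$ be the set of $u\in\C^A$ such that $u|_Q=\sum_{v\in Q}u_vx^v$ lies in $\cM_Q$ for every $2$-cell $Q$. Put
\[
f_{t,u}=\sum_{v\in A}u_ve^{2\pi it(v)}x^v,\qquad\theta_h=\sum_v h(v)\,u_v\frac{\partial}{\partial u_v}\quad(h\in PL(\cS)).
\]
On periods of $f_{t,u}$, the derivative in $t$ in the direction $h$ equals $2\pi i\theta_h$. If $\cS$ is a triangulation with vertex set $V$, then $PL(\cS)=\C^V$, and $f_t=f_{t,u}$ for the indicator function $u$ of $V$.

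\begin{lemma}\label{lem:gkz}
Fix a compact set $B\subset\cM_\cS$, a function $h\in PL(\cS)$, and a sufficiently large $r$. Let $k\geq2$ be at least the number of $2$-cells. For $u\in B$ and deep $t$, of depth $\lambda$, the polynomial $f_{t,u}$ is nondegenerate. Its periods $F=\Pi_{f_{t,u}}(\gamma)$, as functions of $u$, satisfy:
\begin{enumerate}
\item[(i)] $\|F\|_{r+1}\le C\|F\|_r$;
\item[(ii)] $\|\theta_h^kF\|_r\le Ce^{-c\lambda}\|F\|_r$;
\item[(iii)] if $B$ is a ball, $h$ is real and strictly convex, and $t=\zeta h$ with $\Re\zeta$ bounded, then $\|F\|_r\le C_\eps e^{\eps\Im\zeta}\|\gamma\|$ for every $\eps>0$.
\end{enumerate}
\end{lemma}

The proof uses only \eqref{eqn:gkz}, and is given in Appendix \ref{sec:app}.

Let $Q$ be a $2$-cell, and let $\ell$ be the affine function equal to $t$ on $Q$. Then $f_{t,u}$ is a rescaling of $f_{t-\ell,u}$, which tends to $u|_Q$ as the depth grows. A compact subsurface $\Sigma'$ onto which the limit curve retracts therefore persists in $\Sigma_{f_{t,u}}$. This gives a flat \emph{specialization map}
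\[
\spe:\Gamma_{u|_Q}\longrightarrow\Gamma_{f_{t,u}}.
\]
The period of $\spe(\gamma)$ converges to that of $\gamma$, locally uniformly in $u$. In particular $\spe$ is injective. Its cokernel embeds in $H_1(\Sigma_{f_{t,u}},\Sigma')$, and so is torsion free. If $t$ is imaginary and the nonzero $u_v$ have positive real parts, then $\rho\circ\spe=\rho$.

\subsection{Toric stacks}
The cones over the cells of $\cS$ define a toric variety $X_\cS$, projective over $X_\Delta$, with an affine chart $X_Q$ for each $2$-cell $Q$. A regular triangulation $\cT$ with vertex set $V$ defines a smooth toric Deligne--Mumford stack $\cY_\cT$. It has trivial canonical bundle, and trivial stabilizers in codimension one. Its Grothendieck group has rank $\vol(\Delta)$ and is generated by the line bundles $\cO(D)$, $D\in\Z^V$ \cite{BH06}. We call its simple zero-dimensional sheaves \emph{point sheaves}. They form finitely many torus orbits.

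Suppose that $\cT$ refines $\cS$. We write $\cL_\cS\subset D^b(\cY_\cT)$ for the complexes supported over finitely many points of $X_\cS$. This category is the orthogonal sum of its \emph{blocks}, one for each point. We write $\cL_Q$ for the sum of the blocks over $X_Q$, and $\cY_Q$ for the preimage of $X_Q$. A sufficiently divisible strictly convex $h\in PL(\cS)$ defines a very ample line bundle on $X_\cS$, with pullback $L=\cO(h|_V)$. We call such an $h$ a \emph{polarization} of $\cS$.

\subsection{Flips and bisections}\label{subsec:circuit}
We need two kinds of modification. Each is given by a regular subdivision $\cS$ and lattice points with $a+a'=b+b'$.
\begin{itemize}
\item \emph{Flip.} The points $a,b,a',b'$ are the vertices of a parallelogram of $\cS$, and the other cells are triangles. Inserting $[b,b']$ gives $\cT_+$, and inserting $[a,a']$ gives $\cT_-$.
\item \emph{Bisection.} $\cS=\cT_-$ is a triangulation, $[a,a']$ is an edge, and $b=b'$ is its midpoint. Joining $b$ to the opposite vertices gives $\cT_+$.
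\end{itemize}
Both $\cT_\pm$ are regular. Let $V$ be the vertex set of $\cT_+$, put $\cY_\pm=\cY_{\cT_\pm}$, and set
\[
\deg t=t(a)+t(a')-t(b)-t(b').
\]
The \emph{window} is the set of $D\in\Z^V$ of degree $0$ or $1$. For a bisection, the coefficient $D(b)$ is ignored on $\cY_-$.

Let $Q$ be a cell of $\cS$ containing $a$ and $a'$, and let $n=\vol(Q)/2$. Over $X_Q$, the pair $\cY_\pm$ is the quotient by an abelian group of order $n$ of the Atiyah flop, or of the pair formed by $T^*\mathbb P^1\times\C$ and $[\C^2/{\pm1}]\times\C$. On $\cY_Q$ there are $n$ classes of $D$ in each degree. Let $\chi_j$ be the sum of the functionals $\chi(\cO(D),-)$ over the classes of degree $j$, and put
\begin{equation}\label{eqn:Ztau}
Z_\tau=\frac{(1-\tau)\chi_0+\tau\chi_1}{n}.
\end{equation}
We use the equivariant forms of the following classical facts \cite{Kaw05,HL15,VdB04,Tod08,NN11}.

\begin{itemize}
\item[(F1)] There is a torus-equivariant Fourier--Mukai equivalence $D^b(\cY_+)\cong D^b(\cY_-)$ over $X_\cS$. It is the identity on the open torus, and sends $\cO(D)$ to $\cO(D)$ for $D$ in the window. These line bundles form a tilting bundle over each chart. So $\cL_Q$ has a heart $\cH$ consisting of modules of finite length. For a bisection, $\cH$ consists of the zero-dimensional sheaves on $\cY_-$.
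\item[(F2)] For $\Im\tau>0$, the charge $Z_\tau$ defines \emph{slope stability} on $\cL_Q$, for which $\cP(-1,0]$ consists of the sheaves on $\cY_+$. The stable sheaves are the point sheaves and the line bundles on the reduced exceptional fibres. For a flip, the same holds on $\cY_-$ when $\Im\tau<0$.
\item[(F3)] For $0<\Re\tau<1$, the charge $Z_\tau$ defines a stability condition with $\cP(-\frac12,\frac12]=\cH$. It agrees with slope stability where both are defined.
\end{itemize}

The periods are given by the same formula.

\begin{lemma}\label{lem:local}
Let $Q$ be as above, and let $t\in\C^{V\cap Q}$ satisfy $0<\Re\deg t<1$. Define $\tau$ with $0<\Re\tau<1$ by $\tau=\deg t$ for a flip, and by $2\cos\pi\tau=e^{-\pi i\deg t}$ for a bisection. Then $f_t\in\cM_Q$, and
\[
\Pi_{f_t}=\frac{1-\tau}{n}\sum_{\deg D=0}\rho_D+\frac{\tau}{n}\sum_{\deg D=1}\rho_D .
\]
If instead $Q$ is a triangle and only its vertices occur in $f_t$, then $\Pi_{f_t}=\vol(Q)^{-1}\sum_D\rho_D$. All sums are over classes modulo integral affine functions.
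\end{lemma}

\begin{proof}
After rescaling, the curve is the preimage under an isogeny $x\mapsto(X,Y)$ of the curve defined by
\[
1+X+Y+e^{2\pi i\tau}XY,\qquad 1+2\cos(\pi\tau)X+X^2+Y,\qquad\text{or}\qquad 1+X+Y.
\]
The isogeny has degree $n$, $n$ or $\vol(Q)$. Pushing a cycle forward multiplies its period by this degree. The preimage of a plane downstairs is the union of the planes in the corresponding sum. So we may assume that the degree is one.

In the last case $\Gamma=\Z\delta$. In the other two, the curve is the graph of a rational function $Y(X)$ which has exactly two zeros or poles in $\C^\times$, with ratio $e^{2\pi i\tau}$. Join these two points by two arcs that together encircle the origin. The cylinders of circles $|Y|=\text{const}$ over the arcs, ending on small loops about the punctures, are relative cycles with periods $1-\tau$ and $\tau$. The planes defining $\rho_0$ and $\rho_1$ project to the rays bisecting these two sectors, in that order. So the two cycles are dual to $\rho_0,\rho_1$, and $\Gamma$ has rank two.
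\end{proof}

\section{$\Pi$-stability for parallelograms}\label{sec:par}

From now on $\Delta$ is a parallelogram with primitive edges and with interior lattice points. Its vertex set is $V=\{a,b,a',b'\}$, and $n=\vol(\Delta)/2$. We apply \S\ref{subsec:circuit} to the flip with $\cS=\{\Delta\}$. Let $\cD=\cL_\Delta$ be the category of complexes on $\cY_\pm$ with proper support, and let $K=K_0(\cY_+)^*$. The $2n$ line bundles in the window form a basis of $K_0(\cY_+)$. The dual basis of $K$ consists of simple objects of $\cH$: objects $S_1,\dots,S_n$ dual to the bundles of degree $1$, and $S_1',\dots,S_n'$ dual to those of degree $0$. The other simple objects are skyscraper sheaves. The $S_i$ are spherical and mutually orthogonal, being the equivariant forms of $\cO_{\mathbb P^1}(-1)[1]$.

Let $\Aut$ be the group generated by the spherical twists $T_i$ in the $S_i$ and by tensor products with line bundles on $\cY_+$ and on $\cY_-$. Its elements are Fourier--Mukai equivalences which preserve $\cD$ and fix the skyscraper sheaves of the open torus.

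Let $\cE$ be the space of triples $(f,\sigma,\iota)$, where $f\in\cM_\Delta$, $\iota:K\to\Gamma_f$ is an isomorphism, and $\sigma\in\Stab(\cD)$ has central charge $\Pi_f\circ\iota$. By (S1), $\cE\to\cM_\Delta$ is a local homeomorphism. Two sections over a connected set are either equal or disjoint. It follows that $\cE/\Aut\to\cM_\Delta$ has the same two properties, and that $\cE\to\cE/\Aut$ is a covering.

\begin{defn}
A {\bf $\Pi$-structure} on a space mapping to $\cM_\Delta$ is a continuous lift to $\cE/\Aut$.
\end{defn}

On a simply connected space, a $\Pi$-structure is represented by a family $(\sigma,\iota)$, unique up to $\Aut$. In this section we prove

\begin{thm}\label{thm:par}
There is a $\Pi$-structure on $\cM_\Delta$ extending that of Lemma \ref{lem:seed} below.
\end{thm}

\subsection{Polynomials with four terms}
For $t\in\C^V$ put $\tau=\deg t$. The polynomial $f_t$ is nondegenerate exactly when $\tau\notin\Z$. Let $\cM^0\subset\cM_\Delta$ be the set of these polynomials.

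\begin{lemma}\label{lem:seed}
There is a $\Pi$-structure on $\cM^0$ which, over $\pm\Im\tau>0$, is represented by slope stability on $\cY_\pm$, with $\rho_D\circ\iota=\chi(\cO(D),-)$ for all $D$. The classes $\iota(S_i)$ are the vanishing cycles at $\tau=0$. If $\Re\tau$ is bounded and $|\Im\tau|\ge1$, then semistable objects satisfy $\|E\|\le C|Z_\tau(E)|$ with $C$ independent of $\tau$.
\end{lemma}

\begin{proof}
Trivialize $\Gamma$ over the union of the strip $0<\Re\tau<1$ and the two half-spaces $\pm\Im\tau>0$. This union is simply connected.

At $\tau=0$ the curve acquires $n$ nodes, lying over $(X,Y)=(-1,-1)$. Each has a small vanishing disc $\gamma_i\in\Gamma$. The planes defining the $\rho_D$ of degree $0$ stay away from the nodes. Those of degree $1$ lie over $\arg X=\arg Y=\pi-\pi\Re\tau$, and each approaches exactly one node. The image of $\gamma_i$ under the isogeny is the vanishing disc of period $\pm\tau$, which meets this plane with intersection number $\pm1$. The same holds at $\tau=1$ with the two degrees exchanged. Hence the $2n$ vanishing discs, suitably oriented, are dual to the $2n$ functionals $\rho_D$ in the window. Since $\Gamma$ has rank $2n$, there is a unique isomorphism $\iota$ with $\rho_D\circ\iota=\chi(\cO(D),-)$ for $D$ in the window.

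On $\cY_+$ the divisors $\one_a$ and $\one_{a'}$ are disjoint. The resulting Koszul relation expresses every $[\cO(D)]$ in terms of the window. To extend our formula to all $D$ over $\Im\tau>0$, we need the same relation
\begin{equation}\label{eqn:SR}
(\mu_a-1)(\mu_{a'}-1)=0
\end{equation}
for the monodromies $\mu_v$ of rotating $c_v$. Write $f=c_a+X+Y+c_{a'}XY$ with $c_a$ and $c_{a'}$ small. On the region $|XY|\ge\frac12$, the family of pairs $(\TT,\Sigma_f)$ extends as a locally trivial family across $c_a=0$. So $\mu_a$ is represented by a diffeomorphism supported in $|XY|\le\frac12$. Likewise $\mu_{a'}$ is supported in $|XY|\ge2$. This gives \eqref{eqn:SR}. The case $\Im\tau<0$ is symmetric.

By Lemma \ref{lem:local}, $\Pi\circ\iota=Z_\tau$. So (F2) and (F3) give a continuous family of stability conditions with the correct charges. Translation of $t$ by $D$ acts on $(\sigma,\iota)$ as tensor product with $\cO(D)$ on $\cY_\pm$. Hence the family descends to a $\Pi$-structure on $\cM^0$. Finally, a stable object with charge $(j-\tau)/n$, $j\in\Z$, has norm $O(1+|j|)$, and the remaining stable objects are point sheaves, up to shift. This gives the estimate.
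\end{proof}

\subsection{Near the nodal curve}
Since the edges of $\Delta$ are primitive, a polynomial with nonzero vertex coefficients is degenerate only if its curve is singular in $\TT$. Near a curve whose singularities are nodes, let $\gamma_i$ be the vanishing discs. Their periods $w_i=\Pi(\gamma_i)$ are holomorphic, and $w_i$ is a unit times the corresponding critical value of $f$. By Picard--Lefschetz theory, the monodromy around $w_i=0$ is $\gamma\mapsto\gamma+\ell_i(\gamma)\gamma_i$, with $\ell_i(\gamma_j)=0$ for all $j$. Moreover,
\begin{equation}\label{eqn:PL}
\Pi(\gamma)=\sum_i\frac{\ell_i(\gamma)}{2\pi\sqrt{-1}}\,w_i\log w_i+(\text{holomorphic}).
\end{equation}
Consider a $\Pi$-structure near a curve with a single node, with vanishing disc $\gamma_0$. The local system $\Gamma/\Z\gamma_0$ is trivial there. We call the $\Pi$-structure \emph{tame} if
\[
\|\iota(E)\bmod\gamma_0\|\le C|Z(E)|
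\]
for all semistable $E$, uniformly near that curve.

Let $f_*$ be the polynomial $f_t$ with $t=0$. Its curve has $n$ nodes.

\begin{lemma}\label{lem:node}
The $\Pi$-structure of Lemma \ref{lem:seed} extends to $U\cap\cM_\Delta$ for a small ball $U\subset\C^A$ about $f_*$. The extension is tame at every one-nodal curve in $U$.
\end{lemma}

\begin{proof}
For $\nu\in\Z^n$, let $\cH_\nu$ be the heart containing the $S_i[-\nu_i]$ obtained from $\cH$ by repeated simple tilts at the shifts of the $S_i$. These tilts commute by orthogonality. Each $\cH_\nu$ has finite length, and increasing $\nu_i$ by $2$ amounts to applying $T_i$ (see \cite[\S7]{BS15}). The simple objects of $\cH_\nu$ are the $S_i[-\nu_i]$, the skyscraper sheaves, and $n$ objects whose classes are the $[S'_j]$ modulo the $[S_i]$.

We first compare monodromies. For small $\tau$, the only stable objects in Lemma \ref{lem:seed} whose phases are not close to an integer are the shifts of the $S_i$. So the heart $\cP(-\frac12,\frac12]$ at $\arg\tau=\pm\pi$ is $\cH_{\pm(1,\dots,1)}$. The element $\Phi\in\Aut$ realizing the loop around $\tau=0$ takes one of these hearts to the other, as does $\prod T_i$. Hence $\Phi^{-1}\prod T_i$ permutes the classes of the simple objects, and has finite order on $K$. It acts trivially on the span of the $[S_i]$ and on the quotient by that span, so it is the identity on $K$. Comparing coefficients of $[S_i]$, we find that the loop around $w_i=0$ acts on $\iota$ as $T_i$ does.

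On the universal cover of $U\cap\cM_\Delta$, let $\varphi_i=\frac1\pi\arg w_i$, normalized to vanish for small $\tau>0$ in $\cM^0$. Define $\nu$ by $\varphi_i-\nu_i\in(-\frac12,\frac12]$. We take the central charge $\Pi\circ\iota$ and the heart $\cP(-\frac12,\frac12]=\cH_\nu$. This rule is equivariant under the $T_i$, so we may assume $\nu\in\{0,1\}^n$. By \eqref{eqn:PL}, for small $U$ the simple objects other than the $S_i[-\nu_i]$ have charges as close as we like to $1/n$ or $1$. So the rule defines stability conditions.

There are no extensions between the $S_i[-\nu_i]$. Consider an indecomposable object of $\cH_\nu$ different from all of them, viewed as a representation of the Ext-quiver. Its dimension at the vertex $S_i[-\nu_i]$ is at most the sum of its dimensions at the neighbouring vertices, counted once for each arrow; otherwise a simple summand would split off. So, for small $U$, every stable $E\in\cH_\nu$ other than the $S_i[-\nu_i]$ has phase in $(-\frac14,\frac14)$ and satisfies $\|E\|\le C|Z(E)|$. This implies tameness.

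It also shows that for small $\eta$, the heart $\cP(\eta-\frac12,\eta+\frac12]$ is the $\cH_\nu$ determined by the numbers $\varphi_i-\eta$. Near any given point this heart is constant for suitable $\eta$. So the family is continuous.
\end{proof}

\subsection{A family of annuli}
Assign the height $4n$ to $a$ and the height $0$ to the other vertices. Let $h_-$ and $h_+$ be the lower and upper envelopes of these heights on $\Delta$. An interior lattice point $v$ has coordinates $\alpha,\beta\in\frac1n\Z\cap(0,1)$ along the two sides, and
\[
h_+(v)-h_-(v)=4n\min(\alpha,\beta,1-\alpha,1-\beta)\ge4.
\]
Let $G$ be the vector space of tuples $g=(g_v)$, indexed by the interior lattice points, where $g_v\in\C[z^{\pm1}]$ has all exponents strictly between $h_-(v)$ and $h_+(v)$. At least three consecutive exponents are allowed for each $v$. Put
\[
f^{g}(z)=z^{4n}x^a+x^{a'}+x^b+x^{b'}+\sum_vg_v(z)x^v,\qquad z\in\C^\times.
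\]
We call $g$ \emph{generic} if every singular curve in this family has a single node and no other singularity, and the period of its vanishing disc has a simple zero in $z$.

\begin{lemma}\label{lem:annuli}
\begin{enumerate}
\item[(i)] For each ball about $0$ in $G$ there is $R$ with the following property. For $g$ in the ball and $|z|^{\pm1}\ge R$, the polynomial $f^g(z)$ is nondegenerate, and the $\Pi$-structure at $g=0$ extends to a $\Pi$-structure $\mathfrak s_\infty$ on the set of these $(g,z)$.
\item[(ii)] The generic $g$ form an open set. If $f^{g_0}(z_0)$ is nondegenerate, this set contains a dense Zariski open subset of the affine space $\{g:g(z_0)=g_0(z_0)\}$. It also contains a dense Zariski open subset of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $z=e^{2\pi i\zeta}$ with $0\le\Re\zeta\le1$. As $z\to0$ we have $f^g(z)=f_{t,u}$ for the triangulation $\cT_+$. Here $t=\zeta h_-$, and $u$ is within $O(|z|^c)$ of the indicator function of $V$. Lemma \ref{lem:gkz} gives nondegeneracy, and its part (iii) gives
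\[
|\Pi_{f^g(z)}(\gamma)-\Pi_{f^0(z)}(\gamma)|\le C|z|^{c/2}\|\gamma\|.
\]
Now apply the estimate in Lemma \ref{lem:seed} and (S1). For $z\to\infty$, use $\cT_-$ and $t=\zeta h_+$.

(ii) Openness follows from (i), which confines the singular curves to a compact annulus. The locus of singular curves is irreducible, since it is the image of an open subset of a vector bundle over $\TT$. At a node $x$, the differential of the critical value is $\sum x^vdc_v$. So the $n$ branches through $f_*$ are distinct hypersurfaces. It follows that the singular curves that are not one-nodal have codimension at least two. Tangency at a one-nodal curve is also a condition of codimension two on the jet $(z,g(z),g'(z))$. This jet depends submersively on $(g,z)$. That remains true for $z\ne z_0$ when $g(z_0)$ is fixed, because three consecutive exponents are available. So the nongeneric $g$ form a constructible set of positive codimension in both spaces.
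\end{proof}

\subsection{Proof of Theorem \ref{thm:par}}

\begin{claim*}
For generic $g$, the $\Pi$-structure $\mathfrak s_\infty$ extends to all $z\in\C^\times$ with $f^g(z)\in\cM_\Delta$.
\end{claim*}

\begin{proof}[Proof of Claim]
Choose a smooth path $g_s$, $0\le s\le1$, from $0$ to $g$ which is generic for $s>0$. Choose $R$ for a ball containing the path. Let $\Omega_s$ be the annulus $R^{-1}\le|z|\le R$, punctured at the finitely many singular curves of the family $f^{g_s}$. Call a $\Pi$-structure on $\Omega_s$ \emph{admissible} if it is tame at the punctures and equals $\mathfrak s_\infty$ on the boundary. An admissible structure exists for some small $s=s_1>0$: use Lemma \ref{lem:node} near the points $z^{4n}=1$, and deform the structure on $\cM^0$ by (S1) on the remaining compact set.

For $s\in[s_1,1]$ the punctures move smoothly and stay distinct. Near each of them $w=\Pi(\gamma_0)$ is a coordinate. Choose Hermitian norms $\|\cdot\|_{s,z}$ on $\Gamma\otimes\C$, smooth in $(s,z)$, such that in a fixed neighbourhood of each puncture
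\begin{equation}\label{eqn:norm}
\|\gamma\|_{s,z}^2=\|\gamma\bmod\gamma_0\|^2+|\Pi(\gamma)|^2,
\end{equation}
with a constant norm in the first term. For flat $\gamma\neq 0$, the logarithm of \eqref{eqn:norm} is subharmonic in $z$. By compactness away from the punctures, there is $C_0$ such that $\log\|\gamma\|_{s,z}+C_0|z|^2$ is subharmonic everywhere, for all $s$ and $\gamma$.

Suppose we have an admissible structure on $\Omega_s$. Put
\[
\kappa(z)=\sup_{E\ \text{semistable}}\|\iota(E)\|_{s,z}/|Z(E)|.
\]
This function is single-valued, since it is unchanged by $\Aut$. By Lemma \ref{lem:psh}, $\log\kappa+C_0|z|^2$ is subharmonic. By tameness it is bounded above near the punctures, so it obeys the maximum principle. On the boundary it is determined by $\mathfrak s_\infty$, and is bounded independently of $s$. Therefore
\begin{equation}\label{eqn:kappa}
\kappa\le\kappa_*\quad\text{on }\Omega_s,\qquad\text{with $\kappa_*$ independent of }s\in[s_1,1].
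\end{equation}

Identify the surfaces $\Omega_s$ by an isotopy which fixes the boundary and preserves $w$ near each puncture. Under this identification,
\[
|\Pi_{s'}(\gamma)-\Pi_s(\gamma)|\le C|s'-s|\,\|\gamma\|_{s,z}
\]
uniformly. Away from the punctures this follows from compactness. Near a puncture the logarithmic terms in \eqref{eqn:PL} cancel. The difference is then smooth in $(s,s',w)$ and vanishes on $\gamma_0$, so it is bounded by $C|s'-s|\,\|\gamma\bmod\gamma_0\|$.

By \eqref{eqn:kappa} and (S1), the structure deforms to $\Omega_{s'}$ whenever $|s'-s|\le\eta_0/(C\kappa_*)$. The new structure equals $\mathfrak s_\infty$ on the boundary. It is tame, because masses change by a bounded factor and $\|\iota(E)\|_{s,z}\le\kappa_*m_s(E)$ for every object. The step length is independent of $s$, so we reach $s=1$.
\end{proof}

The extension in the Claim is obtained by lifting paths that start near $z=0$. So it depends continuously on $(g,z)$. By Lemma \ref{lem:annuli}(ii), the map $(g,z)\mapsto(z,g(z))$, restricted to generic $g$ and nondegenerate polynomials, is a surjective submersion with connected fibres. Hence the $\Pi$-structure descends to the space $\mathcal U$ of pairs consisting of $z$ and the interior coefficients of a nondegenerate polynomial.

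Extend it by the rescaling action to $\mathcal U\times(\C^\times)^3$. This is a connected Galois cover of $\cM_\Delta$, pulled back from an isogeny onto $(\C^\times)^V$. The structure is invariant under the deck group on the preimage of $\cM^0$, and so it is invariant everywhere. It therefore descends to $\cM_\Delta$. \qed

\section{Large volume limits}

We now study the $\Pi$-structure of Theorem \ref{thm:par} in the tropical regions of $\cM_\Delta$.

\subsection{Uniform estimates}
Write $\sigma_{t,u}$ for a local representative of the $\Pi$-structure at $f_{t,u}$.

\begin{prop}\label{prop:uniform}
In the setting of Lemma \ref{lem:gkz}, every $\sigma_{t,u}$-semistable object satisfies
\[
\|Z(E)\|_r\le C|Z(E)|,\qquad|\theta_hZ(E)|\le\frac C\lambda|Z(E)|.
\]
Thus $\sigma_{t,u}$ is Lipschitz in $u$, uniformly in $t$. It has Lipschitz constant $O(1/\lambda)$ in $t$ in the direction $h$.
\end{prop}

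\begin{proof}
For the first inequality, enlarge $B$ slightly and apply Proposition \ref{prop:apriori} to balls of fixed radius in $u$, using Lemma \ref{lem:gkz}(i). For the second, consider the disc $\zeta\mapsto(t+\eps\lambda\zeta h,u)$, $|\zeta|<1$. For small fixed $\eps$, the depth is at least $\lambda/2$ on this disc. By Lemma \ref{lem:gkz}(ii) and the first inequality, semistable objects satisfy $|\partial_\zeta^kZ|\le C\lambda^ke^{-c\lambda}|Z|$ on it. Proposition \ref{prop:apriori} with $e=1$ and $r=k-1$ gives $|\partial_\zeta Z|\le C|Z|$ at $\zeta=0$.
\end{proof}

\subsection{Geometric triangulations}
Let $\cT$ be a triangulation of $\Delta$, with vertex set $V$, which is reached from the triangulation with diagonal $[b,b']$ by flips, bisections and their inverses. We identify $D^b(\cY_\cT)$ with the category of \S\ref{sec:par} by the equivalences (F1). Then $K=K_0(\cY_\cT)^*$. We consider representatives $(\sigma_t,\iota)$ over the convex set of deep $t\in\C^V$ that are obtained by continuation from slope stability.

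The torus of $X_\Delta$ acts trivially on $K$ and fixes slope stability. By (S1), it fixes all stability conditions obtained by continuation.

\begin{defn}
$\cT$ is {\bf geometric} if some such representative satisfies the following for all deep $t$ and all $D\in\Z^V$:
\begin{itemize}
\item[(G1)] $\sigma_{t+D}=\sigma_t\otimes\cO(D)$;
\item[(G2)] $\rho_D\circ\iota=\chi(\cO(D),-)$;
\item[(G3)] every point sheaf is $\sigma_t$-semistable, with phase in $(-\frac12,\frac12)$.
\end{itemize}
\end{defn}

The initial triangulation is geometric by Lemma \ref{lem:seed}. Our aim is to prove

\begin{prop}\label{prop:move}
Let $\cT$ and $\cT'$ be the two triangulations of a flip or a bisection, in either order. If $\cT$ is geometric, then so is $\cT'$.
\end{prop}

We begin by locating the classes supported over a cell, and the objects of small mass.

\begin{lemma}\label{lem:lattice}
Suppose that $\cT$ satisfies (G2) and refines $\cS$, and let $Q$ be a $2$-cell of $\cS$. Put $K_Q=K_0(\cY_Q)^*\subset K$. Then $\iota|_{K_Q}=\spe\circ\iota_Q$ for an isomorphism $\iota_Q:K_Q\to\Gamma_{u|_Q}$, and $\rho_D\circ\iota_Q=\chi(\cO(D),-)$.
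\end{lemma}

\begin{proof}
By convexity of $Q$, the complement of $\cY_Q$ is the union of the divisors $\one_v$, $v\notin Q$. So $K_Q$ consists of the functionals whose value on $\cO(D)$ depends only on $D|_Q$. By \S\ref{subsec:trop} we have $\rho_D\circ\spe=\rho_{D|_Q}$. Hence $\iota^{-1}\spe(\Gamma_{u|_Q})\subset K_Q$. Both lattices have rank $\vol(Q)$, and the first is saturated in $K$. So they are equal.
\end{proof}

\begin{lemma}\label{lem:light}
Suppose that $\cT$ refines $\cS$, and let $L$ come from a polarization of $\cS$. Let $\sigma\in\Stab(\cD)$ satisfy $d(\sigma,\sigma\otimes L)\le1/k$, where $k$ is a positive integer. If all nonzero objects of $\cL_\cS$ have mass at least $\mu$, then every object of mass less than $k\mu/14$ lies in $\cL_\cS$.
\end{lemma}

\begin{proof}
Let $E\notin\cL_\cS$. The image of its support in $X_\cS$ is projective, of dimension $j=1$ or $2$. Then $j$ general sections of $L^k$ cut this image in a finite set with at least $k$ points. The tensor product of $E$ with their Koszul complex is therefore a direct sum of at least $k$ nonzero objects of $\cL_\cS$. Tensoring with $L^{-k}$ multiplies masses by at most $\exp(1)$. By (S3), $k\mu\le(1+\exp(1))^2m(E)<14\,m(E)$.
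\end{proof}

\begin{lemma}\label{lem:tube}
Suppose that $\cT$ satisfies (G1) and (G2). There are $\lambda_0,\mu>0$ with the following property. If (G3) holds at one $t$ of depth at least $\lambda_0$, then it holds at all such $t$. At these $t$, every nonzero object has mass at least $\mu$, and every object of $\cP_t(-\frac12,\frac12]$ of mass at most $3$ is a zero-dimensional sheaf.
\end{lemma}

\begin{proof}
Apply Lemmas \ref{lem:lattice} and \ref{lem:local} to the triangles of $\cT$. As the depth grows, the charge of each point sheaf tends to a number in $(0,1]$, and there are finitely many classes of point sheaves. So for deep $t$ these charges have real part at least some $\mu\in(0,1)$, absolute value less than $2$, and argument close to $0$.

Suppose (G3) holds at such a $t$. Then the zero-dimensional sheaves lie in the heart $\cP_t(-\frac12,\frac12]$. So this heart induces the standard t-structure on $\cL_\cT$, and nonzero objects of $\cL_\cT$ have mass at least $\mu$. By (G1) and Proposition \ref{prop:uniform}, $d(\sigma_t,\sigma_t\otimes L)=O(1/\lambda_0)$. By Lemma \ref{lem:light}, for large $\lambda_0$ all objects of mass at most $3$ lie in $\cL_\cT$. This proves the last two assertions at $t$.

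Let $t'$ be near $t$. The $\sigma_{t'}$-HN factors of a point sheaf have $\sigma_t$-mass at most $3$ and $\sigma_t$-phases close to $0$. So they are zero-dimensional sheaves, and by simplicity there is only one. Thus (G3) is an open condition on $t$. It is closed by (S2), and the set of $t$ of depth at least $\lambda_0$ is convex.
\end{proof}

\subsection{The decoupling limit}
Let $\cT$ be geometric, refining a regular subdivision $\cS$ with polarization $h$. Let $t_0\in\C^V$ be such that $t_0+i\lambda h$ has depth at least $\lambda_0$ for $\cT$ whenever $\lambda$ is large. Let $u(s)$, $0\le s\le1$, be a smooth path in $\cM_\cS$ starting at the coefficient vector of $f_{t_0}$. Continuing $\sigma_{t_0+i\lambda h}$ along the path $f_{i\lambda h,u(s)}$ gives stability conditions $\sigma_{\lambda,s}$.

\begin{prop}\label{prop:limit}
\begin{enumerate}
\item[(i)] For large $\lambda$, every object with $m_{\lambda,s}(E)\le c\lambda$ lies in $\cL_\cS$. If $E\in\cL_\cS$ and $\lambda'\ge\lambda$, then $m_{\lambda',s}(E)\le e^{C/\lambda}m_{\lambda,s}(E)$. In particular, $\cL_\cS$ consists of the objects whose mass stays bounded as $\lambda\to\infty$.
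\item[(ii)] For each $2$-cell $Q$ there is a continuous path of stability conditions $\sigma^\infty_s$ on $\cL_Q$, with lattice $K_Q$ and central charge $\Pi_{u(s)|_Q}\circ\iota_Q$. For each object of $\cL_Q$, the mass and the phases $\phi^\pm$ for $\sigma^\infty_s$ are the limits of those for $\sigma_{\lambda,s}$.
\item[(iii)] The point sheaves of $\cY_Q$ are $\sigma_0^\infty$-stable.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By (G1) and continuation, $\sigma_{(\zeta+1)h,u(s)}=\sigma_{\zeta h,u(s)}\otimes L$. By Lemma \ref{lem:tube} and Proposition \ref{prop:uniform}, masses are bounded below uniformly in $\lambda$ and $s$, and $d(\sigma_{\lambda,s},\sigma_{\lambda,s}\otimes L)\le C/\lambda$. So Lemma \ref{lem:light} gives the first assertion.

If $0\neq E\in\cL_\cS$, then $E\otimes L\cong E$. Hence $\log m_{\zeta h,u(s)}(E)$ is a function of $e^{2\pi i\zeta}$ on a punctured disc. It is subharmonic by Lemma \ref{lem:psh}(iii). It is $O(\log\Im\zeta)$ by Proposition \ref{prop:uniform}, so it extends subharmonically over the puncture. On $\Im\zeta\ge\lambda$ it is therefore bounded by its maximum on $\Im\zeta=\lambda$. That maximum is at most $\log m_{\lambda,s}(E)+C/\lambda$.

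(ii) Fix $s$. On $K_Q$ the central charges $Z_\lambda$ converge to $Z^\infty=\Pi_{u|_Q}\circ\iota_Q$, together with their derivatives in $u$. For large $r$, the function $\gamma\mapsto\|Z^\infty(\gamma)\|_r$ is a norm by \S\ref{subsec:periods}. So Proposition \ref{prop:uniform} gives
\begin{equation}\label{eqn:supp}
\|F\|\le C|Z_\lambda(F)|
\end{equation}
for all semistable $F\in\cL_Q$ and all large $\lambda$. Define $\cP^\infty(\phi)$ to consist of $0$ and the objects of $\cL_Q$ with $\phi_\lambda^\pm\to\phi$. The required vanishing of morphisms is clear.

Let $E\in\cL_Q$. By (i), for large $\lambda$ its HN factors have bounded mass and lie in $\cL_\cS$. They lie in $\cL_Q$, because the blocks are orthogonal. By \eqref{eqn:supp}, their classes belong to a finite set on which $Z^\infty\ne0$. So their phases approach a discrete subset of $\R$. Coarsen the HN filtration by collecting the factors whose phases are near the same point of this subset. The ranges of phases of the coarse factors are separated by gaps. So the coarse filtration is locally constant in $\lambda$, and hence constant for large $\lambda$. It is the required HN filtration for $\cP^\infty$.

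For $0\neq E\in\cP^\infty(\phi)$ we have $m_\lambda(E)\to|Z^\infty(E)|$. This limit is positive, and $Z^\infty(E)$ has phase $\phi$. Summing \eqref{eqn:supp} over the HN factors gives the support property. The limits of masses and phases are as stated, so the Lipschitz bound in $s$ passes to the limit.

(iii) A point sheaf is $\sigma_0^\infty$-semistable by (G3). For large $\lambda$, its $\sigma_0^\infty$-stable factors have $\sigma_{\lambda,0}$-mass at most $3$ and phases close to $0$. By Lemma \ref{lem:tube} they are zero-dimensional sheaves, so there is only one.
\end{proof}

\subsection{Proof of Proposition \ref{prop:move}}
We use the notation of \S\ref{subsec:circuit}, and fix a polarization $h$ of $\cS$. Define $u(y)\in\cM_\cS$ by
\[
u_a=-e^{-2\pi y}\quad(y\in\R,\text{ flip}),\qquad u_b=-2i\sinh\pi y\quad(y\ge0,\text{ bisection}).
\]
The other coefficients are $1$ on $V$ and $0$ elsewhere. We choose logarithms with $\Re\deg t=\frac12$. Then $\tau=\frac12+iy$ in Lemma \ref{lem:local}.

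For $y$ large and $\lambda$ much larger, $f_{i\lambda h,u(y)}$ is deep for $\cT_+$. It is deep for $\cT_-$ when $y$ is very negative (flip) or $y=0$ (bisection). We run this path from the $\cT$ end to the $\cT'$ end. Continuation gives a representative $(\sigma_t,\iota)$ for $\cT'$, independent of the large parameters.

Let $D$ be in the window. Move $\Re t$ linearly, within the strip $0<\Re\deg t<1$, to a point close to $D$. For large $\lambda$ this deforms our path, inside $\cM_\Delta$, to one on which all nonzero coefficients have positive real part. So the functionals $\rho_D$ at the two ends agree. By (F1),
\begin{equation}\label{eqn:window}
\rho_D\circ\iota=\chi(\cO(D),-)\quad\text{on }\cY_{\cT'}\text{, for $D$ in the window.}
\end{equation}

\emph{Step 1: the limits.} We determine the stability conditions of Proposition \ref{prop:limit} along the path. On a cell that does not contain both $a$ and $a'$, the limiting charge is constant, and the point sheaves remain stable of phase $0$. On a cell $Q$ containing both, the limiting charge is $Z_\tau$, by Lemmas \ref{lem:lattice} and \ref{lem:local}. We claim that the limit is the stability condition (F3). By (S1) it is enough to check this at the $\cT$ end, where the point sheaves are stable of phase $0$.

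Let $F\in\cL_Q$ be any other stable object with phase in $(-1,0]$. For each point sheaf $S$, stability and Serre duality give $\Hom(F,S[j])=0$ for $j<0$ and for $j\ge3$. So $F$ is locally a complex of vector bundles in degrees $[-2,0]$. Its support has codimension at least two. By the acyclicity lemma, $F$ is a sheaf. Hence $\cP^\infty(-1,0]$ is contained in the heart of sheaves, and so equals it. The claim follows from (F1)--(F3).

\emph{Step 2: a point of large depth.} At the $\cT'$ end, take $|y|$ large, unless that end is $y=0$. By (F1)--(F3), in the limit the point sheaves of $\cY_{\cT'}$ are stable of phase $0$ and mass at most $1$. Objects of limiting mass at most $4$ have zero-dimensional support, since a sheaf on an exceptional fibre has $|\Im Z_\tau|\ge|y|/n$. The point sheaves form finitely many torus orbits. So Proposition \ref{prop:limit}(i),(ii) gives points $t^*$, arbitrarily deep for $\cT'$, at which:
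\begin{itemize}
\item every point sheaf has mass at most $2$ and phases in $(-\frac18,\frac18)$;
\item every object of mass at most $3$ has zero-dimensional support.
\end{itemize}
By the first property, $\cP_{t^*}(-\frac12,\frac12]$ induces the standard t-structure on $\cL_{\cT'}$. So its objects of mass at most $3$ are zero-dimensional sheaves. Applying this to the HN factors of a point sheaf shows that (G3) holds at $t^*$.

\emph{Step 3: the monodromy.} Let $v$ be a vertex of $\cT'$. By Theorem \ref{thm:par}, translation of $t$ by $\one_v$ acts on $(\sigma_t,\iota)$ as some $\Phi\in\Aut$. By Proposition \ref{prop:uniform}, we may assume $d(\sigma_{t^*},\Phi\sigma_{t^*})<\frac18$. By Step 2, $\Phi$ takes point sheaves to zero-dimensional sheaves.

The kernel of $\Phi$ is therefore a sheaf, flat over the first factor, with zero-dimensional fibres. So it is Cohen--Macaulay of dimension three. Over the open torus it is a line bundle on the diagonal. By flatness, the same holds over the locus with trivial stabilizers. The complement of that locus has codimension at least two, so the line bundle extends to a line bundle $L_v$ on $\cY_{\cT'}$. Cohen--Macaulay sheaves that agree outside codimension two in their supports are isomorphic. Hence $\Phi=-\otimes L_v$.

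Put $L_D=\bigotimes L_v^{D(v)}$. Then $\rho_D(\iota E)=\rho_0(\iota(E\otimes L_D^{-1}))=\chi(L_D,E)$. For $D$ in the window, \eqref{eqn:window} gives $[L_D]=[\cO(D)]$ in $K_0(\cY_{\cT'})$. Taking determinants, we get $L_D\cong\cO(D)$. The window generates the group of all $D$, so (G1) and (G2) hold for $\cT'$. Lemma \ref{lem:tube} now extends (G3) from $t^*$ to all deep $t$. \qed

\section{$\Pi$-stability for all polygons}

We now prove Theorem \ref{thm:main}. Let $\cR$ be the triangulation of $P$ defining $Y$.

\subsection{Reaching the given triangulation}
Suppose that $Q$ is a cell of a regular subdivision $\cS$ whose other cells are triangles, and that $\cS'$ is a regular subdivision of $Q$. Write $\cS[\cS']$ for the subdivision obtained by inserting $\cS'$ and joining the new vertices on $\partial Q$ to the opposite vertices of the adjacent triangles. It is regular: add a small multiple of the heights for $\cS'$ to those for $\cS$.

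Choose a power $N$ of $2$ so large that, after a translation, $P$ lies in the interior of the triangle $\Theta$ with vertices $(0,0)$, $(N,0)$, $(0,N)$. Let $\Delta$ have the vertices
\[
b=(-1,0),\qquad b'=(2N-1,0),\qquad a=(0,N),\qquad a'=(2N-2,-N).
\]
Its edge vectors $(1,N)$ and $(2N-1,-N)$ are primitive.

\begin{lemma}\label{lem:reach}
There is a regular subdivision $\cS$ of $\Delta$, independent of $\cR$, whose cells are $P$ and some triangles, such that $\cS[\cR]$ is geometric.
\end{lemma}

\begin{proof}
The diagonal $[b,b']$ has length $2N$. Bisect it repeatedly until all its lattice points are vertices. Then remove $(1,0),\dots,(N-1,0)$ by inverse bisections, starting with the odd ones. All these triangulations are regular, and the last one, $\cT_0$, has $\Theta$ as a cell. Next bisect the hypotenuse of $\Theta$, then the hypotenuses of the resulting isosceles right triangles, and so on. This ends at $\cT_0[\cR_0]$, where $\cR_0$ is a regular unimodular triangulation of $\Theta$.

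The height functions on $\Theta\cap\Z^2$ for which every point is a vertex of the lower envelope form an open convex set. Along a general segment in this set, the triangulation changes in one quadrilateral at a time. Such a quadrilateral contains no other lattice point, so it is a parallelogram. By Proposition \ref{prop:move}, $\cT_0[\cR_1]$ is therefore geometric for every regular unimodular triangulation $\cR_1$ of $\Theta$.

Finally, take a regular subdivision of $\Theta$ having $P$ as a cell, and pull all the lattice points of $\Theta\setminus P$ in turn. The result is a regular subdivision $\cS_1$ whose cells are $P$ and some triangles, and $\cS_1[\cR]$ is unimodular. Put $\cS=\cT_0[\cS_1]$. Then $\cS[\cR]=\cT_0[\cS_1[\cR]]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Put $\cT=\cS[\cR]$. Then $\cY_P=Y$, and $\cD_0(Y)$ is the block of $\cL_\cS$ over the torus fixed point $o\in X_P$. By Theorem \ref{thm:IU}, its Grothendieck group is $K_P$.

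Extend $f\in\cM_P$ to a vector $u$ by giving the coefficient $1$ to the vertices of $\cS$ outside $P$, and $0$ to the other lattice points outside $P$. On each other cell, $u$ is a trinomial, or an edge polynomial of $f$ plus one monomial. So this embeds $\cM_P$ in $\cM_\cS$. If $f=f_t$ with $t$ deep for $\cR$, then $f_{i\lambda h,u}$ is deep for $\cT$ for all large $\lambda$.

Apply Proposition \ref{prop:limit} to paths in $\cM_P$ starting at such a point. A stability condition on an orthogonal sum restricts to each summand, so we obtain stability conditions on $\cD_0(Y)$. Homotopic paths give the same $\sigma_{\lambda,1}$ for large $\lambda$, and hence the same limit. This defines $\sigma$ on $\widetilde\cM_P$, and we take $\iota=\iota_P$. The map $\sigma$ is continuous with holomorphic central charge, so it is holomorphic. This proves (i).

For (iii), property (G1) passes to the limit, and the formula for $\chi$ is Lemma \ref{lem:lattice}. That formula shows that $\iota(\cO_y)=\delta$ for $y\in Y$, so skyscraper sheaves have charge $1$. They are stable of phase $0$ by Proposition \ref{prop:limit}(iii).

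For (ii), consider a loop in $\cM_P$. By Theorem \ref{thm:par}, continuation along the corresponding loop $f_{i\lambda h,u(s)}$ acts as an element $\Phi\in\Aut$. The same $\Phi$ works for all large $\lambda$. By Proposition \ref{prop:limit}(i), $\Phi$ preserves $\cL_\cS$. By Lemma \ref{lem:lattice} and flatness of $\spe$, it preserves $K_P$. It remains to show that it preserves the block over $o$.

This block is indecomposable, since the fibre over $o$ is connected. So its image lies in one block, whose classes must then include $K_P$. Every point of $X_\cS$ other than $o$ lies in a chart $X_Q$ with $Q\ne P$. Let $v$ be an interior lattice point of $P$. Tensoring with $\cO(\one_v)$ is the identity on $K_Q$, but not on $K_P$, since $\cO(\one_v)$ is nontrivial on $Y$. Hence $\Phi$ maps the block over $o$ into itself. The same applies to $\Phi^{-1}$, and passing to the limit proves (ii).

For (iv), the subdivision $\cS$ is the same for $Y$ and $Y'$. The two representatives of the $\Pi$-structure, continued to a common point of $\cM_P$, differ by an element of $\Aut$. The argument just given shows that the resulting equivalence identifies the two blocks over $o$, together with their limiting stability conditions. \qed

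\begin{remark}\label{rmk:imm}
The derivative of $\Pi_f(\gamma)$ in the direction of a polynomial $\dot f$ is a constant times the integral over $\partial\gamma$ of the residue of $(\dot f/f)\,d\log x_1\wedge d\log x_2$. This residue is a logarithmic form on $\Sigma_f$, and such forms inject into cohomology. So the derivative vanishes for all $\gamma$ exactly when the residue is a combination of $d\log x_1$ and $d\log x_2$. This means that $\dot f$ lies in the span of $f$, $x_1\partial_1f$ and $x_2\partial_2f$. Hence $\sigma$ is an immersion transverse to the orbits of the rescaling action.
\end{remark}

\appendix

\section{Estimates for periods}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:gkz}]
Let $M$ be the semigroup of lattice points in the cone over $\Delta\times\{1\}$, graded by height. Extend $t$ homogeneously to this cone. In the basis $y^p=e^{2\pi it(p)}x^p$ of $\C[M]$, the product is
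\[
y^py^q=\omega(p,q)\,y^{p+q},\qquad\omega(p,q)=e^{2\pi i(t(p)+t(q)-t(p+q))}.
\]
If $p$ and $q$ lie over a common cell, then $\omega(p,q)=1$. Otherwise $|\omega(p,q)|\le e^{-c\lambda}$, for $p$ and $q$ of bounded degree. So, in bounded degrees, the product converges to that of the ring $R_\cS$ obtained by gluing the semigroup rings of the cells. Every lattice point over a cell is a sum of points of height one over that cell, since lattice polygons have unimodular triangulations.

Put $\psi_j=\sum_v\hat v_ju_vy^{\hat v}$ for $j=1,2,3$. The condition $u\in\cM_\cS$ says that the $\psi_j$ have no common zero on $\operatorname{Proj}R_\cS$. So the map $(q_j)\mapsto\sum\psi_jq_j$, from degree $r$ to degree $r+1$, is surjective in $R_\cS$ for all large $r$ and all $u\in B$. For fixed $r$ and deep $t$ it is then surjective in $\C[M]$ as well, with a uniformly bounded right inverse. In particular the $\psi_j$ have no common zero on $\operatorname{Proj}\C[M]$. This says that $f_{t,u}$ is nondegenerate.

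By the second equation in \eqref{eqn:gkz}, a period $F$ defines a linear functional $\Lambda$ on $\C[M]$ by
\[
\Lambda\Big(\prod_v(y^{\hat v})^{\alpha_v}\Big)=\partial_u^\alpha F .
\]
Each $y^p$ is such a product. Differentiating the first equation in \eqref{eqn:gkz} gives $\Lambda(\psi_jy^p)=-p_j\Lambda(y^p)$. So the values of $\Lambda$ in degree $r+1$ are uniformly bounded by those in degree $r$. This proves (i).

For each $2$-cell $Q$, let $\ell_Q$ be the affine function equal to $h$ on $Q$. The operators $\theta$ commute, and $\theta_{\ell_Q}F=0$. Hence
\[
\theta_h^kF=\prod_Q\theta_{h-\ell_Q}F,
\]
where cells are repeated if necessary to obtain $k$ factors. The factor for $Q$ involves only lattice points outside $Q$. So $\theta_h^kF$, and each of its derivatives, is a combination with bounded coefficients of terms $\partial_u^\alpha F$ for which the support of $\alpha$ lies in no cell. Such a term is $O(e^{-c\lambda})$ times some $\Lambda(y^p)$ of the same degree. Thus $\|\theta_h^kF\|_r\le Ce^{-c\lambda}\|F\|_{r+k}$, and (ii) follows from (i).

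For (iii), put $\xi=\Im\zeta$, so that $\partial_\xi=-2\pi\theta_h$ on periods. By (ii), the function $\mathcal N=\sum_{j<k}\eps^{-j}\|\theta_h^jF\|_r$ satisfies
\[
|\partial_\xi\mathcal N|\le(2\pi\eps+C_\eps e^{-c\xi})\,\mathcal N.
\]
Since $\eps>0$ is arbitrary, Gronwall's inequality gives the result.
\end{proof}

\end{document}
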